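\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,stmaryrd,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\md}{\operatorname{md}}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}

\title{A De Giorgi--Nash theorem for multiple valued functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

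\begin{document}

\begin{abstract}
We prove that $Q$-valued minimizers of a uniformly elliptic Dirichlet integral with bounded measurable coefficients are H\"older continuous, in every dimension and codimension. The exponent does not depend on the codimension. The result extends to almost minimizers, to maps into the orbit space of any compact group of orthogonal transformations, and to $Q$-valued maps on Dirichlet spaces with a doubling measure and a Poincar\'e inequality. The proof uses neither inner variations nor a monotonicity formula.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\A_Q(\R^n)$ be the space of unordered $Q$-tuples of points of $\R^n$, with the distance
\[
\G\Big(\sum_\ell\llbracket y_\ell\rrbracket,\sum_\ell\llbracket y'_\ell\rrbracket\Big)^2:=\min_{\sigma}\sum_{\ell=1}^Q|y_\ell-y'_{\sigma(\ell)}|^2 ,
\]
where $\sigma$ ranges over the permutations of $\{1,\dots,Q\}$. F.~Almgren introduced Sobolev functions with values in this space as the linear model for branching minimal surfaces. Their regularity theory starts from the following result.

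\begin{theorem}[{\cite{Alm}; \cite[Theorem 0.9]{DLS}}]\label{t:almgren}
Let $\Omega\subset\R^m$ be open. A function $u\in W^{1,2}(\Omega;\A_Q(\R^n))$ which minimizes the Dirichlet energy is locally H\"older continuous, with an exponent depending only on $m$ and $Q$.
\end{theorem}

For $Q=1$, H\"older continuity has little to do with the Laplacian. By the theorem of E.~De Giorgi and J.~Nash \cite{DG57,Nash}, it holds for every uniformly elliptic operator in divergence form with bounded measurable coefficients. The proof of Theorem \ref{t:almgren}, on the other hand, is tied to the Euclidean metric. For $m\ge3$ it rests on the inequality
\[
\int_{B_r}|Du|^2\le C r\int_{\partial B_r}|Du|^2\qquad\text{with }C<\frac1{m-2},
\]
and the margin in the constant is lost when the coefficients are changed by a fixed factor. Almgren's frequency function is equally sensitive, since its monotonicity comes from differentiating the coefficients. This raises the question whether the De Giorgi--Nash theorem holds for $Q$-valued functions.

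The closest result is due to J.~Goblet and W.~Zhu \cite{GZ}. They prove H\"older continuity of $Q$-valued quasiminimizers, and deduce it for minimizers of $\int a(x)|Du|^2$. Their argument covers $m=2$, while for $m\ge3$ it needs a restriction on the oscillation of $a$. Earlier, P.~Mattila \cite{Mat} had treated general quadratic integrands with constant coefficients in the plane. More recent work concerns critical points for both inner and outer variations \cite{HS,Stat}, or perturbations of the Laplacian \cite{Luchese}. There is also a De Giorgi--Nash theory for harmonic maps into metric spaces with curvature bounded from above \cite{Jost,Lin,EF}. It does not apply here, because $\A_Q(\R^n)$ has no upper curvature bound when $Q,n\ge2$. As far as we know, for $m\ge3$ even continuity was open, already for $Q=2$ and a weight $a$ taking two arbitrary positive values.

In this paper we answer the question affirmatively.

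\subsection{Main results}

Let $\Omega\subset\R^m$ be open, and let $A=(a^{ij})$ be a measurable field of symmetric matrices with
\begin{equation}\label{e:ell}
\Lambda^{-1}|\xi|^2\le\langle A(x)\xi,\xi\rangle\le\Lambda|\xi|^2\qquad\text{for a.e. }x\in\Omega\text{ and all }\xi\in\R^m.
\end{equation}
For a Sobolev function $u=\sum_\ell\llbracket u_\ell\rrbracket$ we define the energy density and the scale invariant energy by
\begin{equation}\label{e:energy}
e(u):=\sum_{\ell=1}^Q\sum_{i,j=1}^m a^{ij}\langle\partial_iu_\ell,\partial_ju_\ell\rangle,\qquad \D(u,B_r):=r^2\fint_{B_r}e(u).
\end{equation}
We write $|u|:=\G(u,Q\llbracket0\rrbracket)$.

\begin{definition}\label{d:min}
A \emph{competitor} for $u$ in a ball $B$ is a $W^{1,2}$ map on $B$, with the same target as $u$, which agrees with $u$ almost everywhere outside a compact subset of $B$. Let $\varepsilon,\kappa\ge0$ and $\gamma\in(0,1]$. A map $u\in W^{1,2}_{loc}$ is an \emph{$(\varepsilon,\kappa,\gamma)$-minimizer} if
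\[
\D(u,B_r)\le(1+\varepsilon)\D(v,B_r)+\kappa^2r^{2\gamma}
\]
for every ball $B_r\Subset\Omega$ and every competitor $v$ in $B_r$. It is a \emph{minimizer} if this holds with $\varepsilon=\kappa=0$.
\end{definition}

\begin{theorem}[H\"older regularity]\label{t:main}
There are $\alpha\in(0,1)$, $\varepsilon_0>0$ and $C$, depending only on $m$, $Q$ and $\Lambda$, with the following property. If $A$ satisfies \eqref{e:ell} and $u\colon\Omega\to\A_Q(\R^n)$ is a minimizer, then $u\in C^{0,\alpha}_{loc}$, and
\begin{equation}\label{e:main}
\G(u(x),u(x'))\le C\Big(\frac{|x-x'|}{r}\Big)^{\alpha}\Big(\fint_{B_r}|u|^2\Big)^{1/2}
\end{equation}
for every ball $B_r\Subset\Omega$ and all $x,x'\in B_{r/4}$. Moreover, every $(\varepsilon_0,\kappa,\gamma)$-minimizer is locally H\"older continuous with exponent $\min\{\alpha,\gamma\}$.
\end{theorem}

\begin{remark}
The exponent has to depend on both $Q$ and $\Lambda$. The $Q$-valued root $z\mapsto\sum_{w^Q=z}\llbracket w\rrbracket$ minimizes the Dirichlet energy in the plane \cite{Alm,Spa}. Its composition with the quasiconformal map $z\mapsto z|z|^{1/\Lambda-1}$ is a minimizer for coefficients satisfying \eqref{e:ell}, and it is homogeneous of degree $1/(Q\Lambda)$. The smallness of $\varepsilon_0$ is necessary as well: for $m\ge3$, vector valued quasiminimizers can be unbounded even when $Q=1$ \cite{DG68,GG}.
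\end{remark}

The space $\A_Q(\R^n)$ is the quotient of $(\R^n)^Q$ by the symmetric group, and the proof applies to other quotients. For a general metric target, $e(u)$ is the Korevaar--Schoen energy density \cite{KS} associated with $A$, which we recall in \S\ref{ss:sobolev}.

\begin{theorem}[Orbit spaces and cones]\label{t:cones}
Let $X$ be either the orbit space $V/G$ of a compact group $G$ of orthogonal transformations of a Euclidean space $V$, or the metric cone over a closed Riemannian manifold. Then Theorem \ref{t:main} holds for maps into $X$, with $|u|$ denoting the distance from the origin and with constants depending only on $m$, $\Lambda$ and $X$. If $G$ is finite, the constants depend on $X$ only through the order of $G$.
\end{theorem}

One example is the space of positive semidefinite matrices with the Bures--Wasserstein distance, which is $\R^{n\times n}/O(n)$ and arises in the study of harmonic maps into Wasserstein space \cite{Lav}. Another is given by the round cones of liquid crystal theory, treated for the Laplacian by R.~Hardt and F.-H.~Lin \cite{HL}.

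The Euclidean structure of the domain can be dispensed with too.

\begin{theorem}[Dirichlet spaces]\label{t:dirichlet}
Let the domain be an open subset of a Dirichlet space with a doubling measure and a Poincar\'e inequality, as in Assumption \ref{a:domain}\,{\rm(D)}. Then Theorem \ref{t:main} holds, on admissible balls, for maps into $\A_Q(\R^n)$, and more generally into $V/G$ with $G$ finite. The constants depend only on the doubling and Poincar\'e constants and on $Q$, respectively on the order of $G$.
\end{theorem}

This covers $\mathrm{RCD}(K,N)$ spaces, Carnot groups and $\R^m$ with a Muckenhoupt $A_2$ weight. It also covers the closure of a bounded Lipschitz domain, where it gives regularity up to the boundary under the natural boundary condition.

\begin{corollary}[Liouville theorem]\label{c:liouville}
Let $u$ be a minimizer on $\R^m$ as in Theorem \ref{t:main} or Theorem \ref{t:cones}. If $|u(x)|=o(|x|^\alpha)$ as $|x|\to\infty$, then $u$ is constant.
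\end{corollary}

All these results follow from one decay statement, Proposition \ref{p:decay}: a map which nearly minimizes the energy in a single ball has small scale invariant energy in some concentric ball of controlled radius. Its proof distinguishes two cases.

If $u$ stays at a distance from a vertex of the target comparable to its oscillation, we freeze the direction of $u$ and minimize over its modulus. This problem is linear, and the square of its solution is a bounded subsolution. The weak Harnack inequality then produces a scale at which the energy is small. Applying that inequality to the square of the modulus is a classical device for small solutions of diagonal systems; see L.~Caffarelli \cite{Caf} and M.~Giaquinta and S.~Hildebrandt \cite{GH}.

If instead $u$ is far from the vertices, it lies for the most part in a region where the target looks like a simpler cone. We fold $u$ into that region, show that the folded map still nearly minimizes, and argue by induction. The folding map and the choice of its center are modelled on Almgren's retraction and clustering lemmas, as presented in \cite[Chapter 3]{DLS}. To join $u$ to the folded map, we use a homotopy through the vertex. It takes the place of S.~Luckhaus' interpolation lemma \cite{Luck}, and it requires nothing of the domain beyond cut-off functions. Because the induction is run on near minimizers, we never have to show that $u$ splits, nor to pass to a limit in the coefficients.

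The argument gives no useful numerical value for $\alpha$, and it says nothing about the size of the branch set.

In Section \ref{s:prel} we set up a calculus which serves for both kinds of domains. Section \ref{s:depth} isolates the property of the targets on which the induction is based. The decay statement is proved in Section \ref{s:decay}, and the main results are deduced from it in Section \ref{s:closing}.

\section{Notation and preliminaries}\label{s:prel}

\subsection{The domain}

\begin{assumption}\label{a:domain}
We work in one of the following two settings.
\begin{itemize}
\item[(E)] $\Omega\subset\R^m$ is open, $\mm$ is the Lebesgue measure, and $\Gamma(f,g):=\langle A\,Df,Dg\rangle$ with $A$ as in \eqref{e:ell}. Balls are Euclidean, and those compactly contained in $\Omega$ are called \emph{admissible}.
\item[(D)] $\Omega$ is open in a locally compact separable space $M$, endowed with a Radon measure $\mm$ of full support and a strongly local regular Dirichlet form with carr\'e du champ $\Gamma$. The intrinsic distance is finite and complete, and it induces the topology. For some $0<R_0\le\operatorname{diam}M$, all balls of radius $r\le R_0$ satisfy
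\[
\mm(B_{2r})\le C_D\,\mm(B_r),\qquad \int_{B_r}|f-f_{B_r}|^2\le C_Pr^2\int_{B_r}\Gamma(f,f),
\]
where $f_B$ is the mean of $f$ on $B$. A ball $B_r\Subset\Omega$ is \emph{admissible} if $r\le R_0/10$.
\end{itemize}
\end{assumption}

We write $\Gamma(f):=\Gamma(f,f)$, and we sum over the components when $f$ is vector valued. Integrals are taken with respect to $\mm$. The space $W^{1,2}(U)$ consists of the functions which are locally in the domain of the form and satisfy $f,\Gamma(f)^{1/2}\in L^2(U)$. Its subspace $W^{1,2}_0(U)$ is the closure of the compactly supported functions, and we extend its elements by zero. Recall that $\Gamma$ obeys the Leibniz and chain rules, and that $\Gamma(f)=0$ a.e.\ on $\{f=0\}$ \cite{BH}.

By the \emph{data} we mean $(m,\Lambda)$ in setting (E) and $(C_D,C_P)$ in setting (D). Unless we say otherwise, $C$ depends only on the data. Balls appearing in the same formula without a center are concentric. A function $f$ is a \emph{subsolution} in $U$ if $\int\Gamma(f,\varphi)\le0$ for all bounded non-negative $\varphi\in W^{1,2}_0(U)$, and a \emph{supersolution} if $-f$ is a subsolution.

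We use the following classical facts on admissible balls, with exponents $p>2$ and $q\in(0,1]$ depending on the data. See \cite[Chapters 7 and 8]{GT} for (E) and \cite{BM,Sturm,HK} for (D).
\begin{itemize}
\item[(S1)] The measure is doubling. For $r'<r$ there is a Lipschitz function $\zeta$ with compact support in $B_r$ such that $0\le\zeta\le1$, $\zeta=1$ on $B_{r'}$ and $\Gamma(\zeta)\le C(r-r')^{-2}$.
\item[(S2)] For $f\in W^{1,2}(B_r)$ one has $\big(\fint_{B_r}|f-f_{B_r}|^p\big)^{1/p}\le Cr\big(\fint_{B_r}\Gamma(f)\big)^{1/2}$. For $f\in W^{1,2}_0(B_r)$ one has $\int f^2\le Cr^2\int\Gamma(f)$.
\item[(S3)] A non-negative subsolution $f$ in $B_r$ satisfies $\esssup_{B_{r/2}}f^2\le C\fint_{B_r}f^2$.
\item[(S4)] A non-negative supersolution $g$ in $B_{4r}$ satisfies $\big(\fint_{B_{2r}}g^q\big)^{1/q}\le C\essinf_{B_r}g$.
\end{itemize}
These statements are unchanged if we divide the distance by $r$, multiply $\Gamma$ by $r^2$ and divide $\mm$ by $\mm(B_r)$. We can therefore normalize any one ball so that it has radius $1$ and measure $1$.

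\subsection{Metric cones}

A \emph{cone} is a complete separable metric space $X$ with a non-empty set of distinguished points, called \emph{vertices}. Each vertex $o$ comes with dilations $y\mapsto\lambda y$, $\lambda\ge0$, such that $1y=y$ and $\lambda(\lambda'y)=(\lambda\lambda')y$. Writing $|y|:=\dist(y,o)$, we require that $|\lambda y|=\lambda|y|$ and
\begin{equation}\label{e:cone}
\dist(\lambda y,\lambda'y')^2-\big(\lambda|y|-\lambda'|y'|\big)^2=\lambda\lambda'\Big(\dist(y,y')^2-\big(|y|-|y'|\big)^2\Big).
\end{equation}
Two consequences of \eqref{e:cone} will be used repeatedly. The first is the inequality
\begin{equation}\label{e:dil}
\dist(\lambda y,\lambda'y')\le|\lambda-\lambda'|\,|y|+\lambda'\dist(y,y').
\end{equation}
The second is that, if $\phi$ is $1$-Lipschitz and $0\le\phi(r)\le r$, then the \emph{radial map with profile $\phi$}, namely $y\mapsto\frac{\phi(|y|)}{|y|}y$, is $1$-Lipschitz. The profile $\min\{r,k\}$ gives the \emph{truncation at radius $k$}.

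The metric cone over a closed Riemannian manifold is a cone, with its tip as vertex. So is an orbit space $V/G$ with the distance $\min_{g\in G}|gy-y'|$. Here $V$ is always finite dimensional, the vertices are the fixed points of $G$, and the dilations are induced by those of $V$. We denote the quotient map by $\pi$.

\subsection{Sobolev maps and their energy}\label{ss:sobolev}

Let $Y$ be a complete separable metric space. Following Yu.~Reshetnyak \cite{Res}, a measurable map $u\colon U\to Y$ is in $W^{1,2}(U;Y)$ if there is $g\in L^2(U)$ such that $F\circ u\in W^{1,2}(U)$ and $\Gamma(F\circ u)\le g^2$ for every $1$-Lipschitz function $F\colon Y\to\R$. For $Y=\A_Q(\R^n)$ in setting (E), this is the usual class \cite{DLS}.

Sobolev maps which agree on the overlap of two open sets can be glued. If $t$ is a real Sobolev function and $\Phi$ is a Lipschitz map defined on $\R\times Y$, then $\Phi(t,u)$ is a Sobolev map. The same holds for $\Phi$ defined on a closed subset containing the values of $(t,u)$.

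\emph{The energy in setting {\rm(E)}.} At almost every $x$, the map $u$ has an approximate metric differential, that is, a seminorm $\md_xu$ on $\R^m$ such that
\[
\operatorname*{ap\,lim}_{x'\to x}\frac{\dist(u(x'),u(x))-\md_xu(x'-x)}{|x'-x|}=0;
\]
see \cite[Section 4]{LW}. We set
\[
e(u)(x):=m\fint_{\mathbb S^{m-1}}\md_xu\big(A(x)^{1/2}\xi\big)^2\,d\xi .
\]
For a $Q$-valued map one has $\md_xu(\xi)^2=\sum_\ell|Du_\ell(x)\xi|^2$, and we recover \eqref{e:energy}.

\emph{The energy in setting {\rm(D)}.} Here we only consider targets $V/G$ with $G$ finite. We need the following observation about vector valued Sobolev functions $w,w'$ and a Borel set $S$:
\begin{equation}\label{e:contr}
|w'(x)-w'(x')|\le|w(x)-w(x')|\ \text{ for all }x,x'\in S\quad\Longrightarrow\quad\Gamma(w')\le\Gamma(w)\ \text{ a.e. on }S.
\end{equation}
Indeed, Kirszbraun's theorem gives a $1$-Lipschitz map $F$ with $w'=F(w)$ on $S$. The inequality $\Gamma(F(w))\le\Gamma(w)$ follows from the chain rule if $F$ is smooth, and in general by mollification and lower semicontinuity. The locality of $\Gamma$ then gives \eqref{e:contr}.

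Let $z\in V$ have stabilizer $H$. The map $\pi$ is an isometry on the set of $H$-fixed points of a small ball around $z$. Hence $V/G$ is covered by countably many Borel sets $P$ on which $\pi$ has an isometric section. We extend this section, component by component, to a Lipschitz map $\sigma_P\colon V/G\to V$, and we define
\[
e(u):=\Gamma(\sigma_P\circ u)\qquad\text{on }u^{-1}(P).
\]
By \eqref{e:contr}, this does not depend on the choices made, and $e(u)=\Gamma(w)$ a.e.\ on any set where $u=\pi\circ w$ for a Sobolev function $w$. Moreover $e(u)\le g^2\dim V$, so $e(u)$ is integrable.

In both settings $e(f)=\Gamma(f)$ for real functions, and we define $\D(u,B_r)$ as in \eqref{e:energy}. For a map into a cone with a chosen vertex, we put $e^\perp(u):=e(u)-\Gamma(|u|)$.

\begin{lemma}[Rules of calculus]\label{l:calc}
Let $u,w$ be Sobolev maps, possibly with different targets, and let $t,\lambda$ be real Sobolev functions.
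\begin{itemize}
\item[$(i)$] Suppose that $\dist(w(x),w(x'))\le a|t(x)-t(x')|+b\dist(u(x),u(x'))$ for all $x,x'$ in a Borel set $S$. Then
\[
e(w)^{1/2}\le a\,\Gamma(t)^{1/2}+b\,e(u)^{1/2}\qquad\text{a.e. on }S.
\]
\item[$(ii)$] If $u$ takes values in a cone, $\lambda\ge0$ and $w=\lambda u$, then $e^\perp(w)=\lambda^2e^\perp(u)$ a.e.
\item[$(iii)$] Let $u_k$ be Sobolev maps such that $\int\big(\dist(u_k,y)^2+e(u_k)\big)$ is bounded for some point $y$. If $u_k$ converges almost everywhere, then the limit is a Sobolev map.
\end{itemize}
\end{lemma}

In particular, $(i)$ shows that $e(u)=e(w)$ a.e.\ on $\{u=w\}$, and that $\Gamma(F\circ u)\le e(u)$ for every $1$-Lipschitz function $F$. Thus $e^\perp(u)\ge0$.

\begin{proof}
Consider first setting (E). At almost every point of $S$ we have $\md w(\xi)\le a|\partial_\xi t|+b\md u(\xi)$ for all $\xi$, and $(i)$ follows from Minkowski's inequality. Likewise, \eqref{e:cone} gives
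\[
\md w(\xi)^2-(\partial_\xi|w|)^2=\lambda^2\big(\md u(\xi)^2-(\partial_\xi|u|)^2\big),
\]
which proves $(ii)$.

In setting (D), split $S$ into countably many sets on which both $u$ and $w$ have isometric lifts $\tilde u$ and $\tilde w$. For $\nu\in(0,1)$, apply \eqref{e:contr} to $\tilde w$ and to the pair $\big(a\nu^{-1/2}t,\ b(1-\nu)^{-1/2}\tilde u\big)$. Minimizing over rational $\nu$ gives $(i)$. For $(ii)$, translate the vertex to the origin. Then $\lambda\tilde u$ is a lift of $w$, and the Leibniz rule gives
\[
\Gamma(\lambda\tilde u)-\Gamma(\lambda|\tilde u|)=\lambda^2\big(\Gamma(\tilde u)-\Gamma(|\tilde u|)\big).
\]
If the functions are unbounded, we truncate them and use locality.

For $(iii)$, let $g$ be a weak subsequential limit of $e(u_k)^{1/2}$ in $L^2$, and let $u$ be the limit of the $u_k$. For every $1$-Lipschitz $F$, the functions $F\circ u_k$ are bounded in $W^{1,2}$. Hence $F\circ u\in W^{1,2}$, and Mazur's lemma gives $\Gamma(F\circ u)\le g^2$.
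\end{proof}

We also record the metric valued Poincar\'e inequality, with a proof which shows that its constant is independent of the target.

\begin{lemma}[Poincar\'e inequality]\label{l:poinc}
There is $C_1$, depending only on the data, such that for every $u\in W^{1,2}(B_r;Y)$ there is $y_0\in Y$ with
\[
\Big(\fint_{B_r}\dist(u,y_0)^p\Big)^{1/p}\le C_1\D(u,B_r)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\{y_j\}$ be dense in $Y$ and put $f_j:=\dist(u,y_j)$. By the weak type estimate for the maximal function, there is a set $S\subset B_{r/2}$ with $\mm(S)\ge\frac12\mm(B_{r/2})$ such that
\[
\fint_{B_\rho(x)}e(u)\le C\fint_{B_r}e(u)\qquad\text{for }x\in S\text{ and }\rho\le r/2.
\]
We may assume that the points of $S$ are Lebesgue points of every $f_j$. Summing (S2) over the balls $B_{2^{-i}r}(x)$ gives $|f_j(x)-(f_j)_{B_r}|\le C\D(u,B_r)^{1/2}$ for $x\in S$. Since $\dist(u(x),u(x'))=\sup_j|f_j(x)-f_j(x')|$, the diameter of $u(S)$ is at most $C\D(u,B_r)^{1/2}$. Take $y_0\in u(S)$ and apply (S2) to $\dist(u,y_0)$. The mean of this function is controlled by its values on $S$, because $\mm(B_r)\le C\mm(S)$.
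\end{proof}

\section{Cones of finite depth}\label{s:depth}

\subsection{Definition and examples}

The following notion expresses that, away from its vertices, a cone looks like a simpler one. In this section $\mathbf B_s(z)$ denotes an open ball in a target.

\begin{definition}[Depth]\label{d:depth}
A family $\X$ of cones has \emph{depth at most $0$} if every point of every $X\in\X$ is a vertex.

It has \emph{depth at most $j$} if there is a family $\X'$ of depth at most $j-1$ such that for every $\eta\in(0,\frac12]$ there is $c\in(0,1]$ with the following property. Whenever $X\in\X$ and $y_0\in X$ is not a vertex, there are:
\begin{itemize}
\item a vertex $o$ of $X$, a point $z\in X$ and a radius $s$ with
\begin{equation}\label{e:chart}
s\ge c\dist(y_0,o),\qquad\dist(y_0,z)\le s/20;
\end{equation}
\item a cone $X'\in\X'$, a vertex $o'$ of $X'$ and a bijection $\psi\colon\mathbf B_s(z)\to\mathbf B_s(o')$ such that $\psi$ and $\psi^{-1}$ are $(1+\eta)$-Lipschitz and $\dist(\psi(y),o')=\dist(y,z)$.
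\end{itemize}
\end{definition}

By induction on $j$, a family of depth at most $j$ has depth at most $j+1$, and a finite union of families of depth at most $j$ has depth at most $j$.

\begin{proposition}[Finite groups]\label{p:finite}
Let $\mathcal O_k$ be the family of all quotients $V/G$, where $V$ has any finite dimension and $G$ has order at most $k$. Then $\mathcal O_k$ has depth at most $k-1$. For $k\ge2$, one can take $\X'=\mathcal O_{k-1}$ and $c=82^{-k-1}$.
\end{proposition}

\begin{proof}
The case $k=1$ is trivial. Let $y_0\in V$ be a point not fixed by $G$, let $o$ be the barycenter of its orbit, and put $d:=|y_0-o|>0$. The function $\ell(g):=|gy_0-y_0|$ satisfies
\[
\ell(gh)\le\ell(g)+\ell(h),\qquad\max_G\ell\ge d.
\]
It has at most $k-1$ non-zero values. So there is $i\in\{1,\dots,k\}$ such that, with $t:=82^{-i-1}d$, no value of $\ell$ lies in $(t,82t]$. It follows that $H:=\{g:\ell(g)\le t\}$ is a proper subgroup of $G$.

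Let $z$ be the barycenter of $Hy_0$. Then $z$ is fixed by $H$, we have $|z-y_0|\le t$, and $|gz-z|>80t$ for $g\notin H$. Put $s:=20t$. If $y,y'\in\mathbf B_s(z)\subset V$ and $g\notin H$, then
\[
|gy-y'|>2s>|y-y'|.
\]
Hence the balls of radius $s$ around the images of $z$ in $V/G$ and in $V/H$ are isometric, by a map which preserves the centers. Finally, \eqref{e:chart} holds by the choice of $t$ and $s$.
\end{proof}

Note that $\A_Q(\R^n)\in\mathcal O_{Q!}$ for every $n$. The next proposition is needed only for Theorem \ref{t:cones}.

\begin{proposition}[Compact groups and smooth cones]\label{p:compact}
If $X$ is as in Theorem \ref{t:cones}, then $\{X\}$ has finite depth.
\end{proposition}

\begin{proof}
The cone over a closed Riemannian manifold has depth at most $1$. Indeed, one uses normal coordinates at the points at distance $1$ from the tip, together with compactness and dilations.

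For $X=V/G$ we argue by induction on the dimension of $G$ and, for a given dimension, on the number of its components. Let $F\subset V$ be the fixed subspace. We may assume that $F\ne V$. For $z\notin F$, the stabilizer $H$ of $z$ is a proper closed subgroup, and it acts on the normal space $N$ of the orbit $Gz$ at $z$. There are finitely many conjugacy classes of stabilizers \cite[Chapter IV]{Bre}. The class of $H$ determines the representation $N$, which is the complement of $\mathfrak g/\mathfrak h$ in $V$. So the cones $N/H$ form a finite family $\X'$ up to isometry, and $\X'$ has finite depth by induction.

Fix $z\notin F$ and $\eta\in(0,\frac12]$, and let $\mathfrak k$ be a complement of $\mathfrak h$ in $\mathfrak g$. The map $(\xi,v)\mapsto\exp(\xi)(z+v)$ is a diffeomorphism from a neighborhood of $0$ in $\mathfrak k\times N$ onto a neighborhood of $z$. Let $P$ be the $N$-component of its inverse. The differential of $P$ at $z$ is the orthogonal projection onto $N$. We can therefore choose $s>0$ so small that:
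\begin{itemize}
\item $P$ is $(1+\eta)$-Lipschitz on $\mathbf B_{3s}(z)\subset V$, and $P(z+v)=v$ for $v\in N$ with $|v|<s$;
\item the normal exponential map of $Gz$ is injective on vectors of length less than $6s$.
\end{itemize}
The map $Hv\mapsto G(z+v)$ is $1$-Lipschitz. It sends $\mathbf B_s(0)\subset N/H$ onto $\mathbf B_s(\pi(z))$ and preserves the distance from the center.

To estimate its inverse, take $v,v'\in N$ of length less than $s$, and let $y'=g(z+v')$ be a point of $G(z+v')$ nearest to $z+v$. Then $y'\in\mathbf B_{3s}(z)$, so we can also write $y'=\exp(\xi)(z+P(y'))$ with $|P(y')|<6s$. By the injectivity of the normal exponential map, $\exp(-\xi)g\in H$ and $P(y')\in Hv'$. Consequently
\[
\dist(Hv,Hv')\le|P(z+v)-P(y')|\le(1+\eta)\dist\big(G(z+v),G(z+v')\big).
\]
This gives a chart $\psi$ as in Definition \ref{d:depth}, of some radius $s(z)$.

Finally, cover the unit sphere of $F^\perp$ by finitely many balls $\mathbf B_{s(z_i)/20}(z_i)$ centered on it. Every point outside $F$ is obtained from a point of this sphere by a dilation and a translation along $F$. The condition of Definition \ref{d:depth} thus holds with $c=\min\{1,\min_is(z_i)\}$.
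\end{proof}

\subsection{Folding a cone into a chart}

\begin{lemma}[Folding and interpolation]\label{l:fold}
Let $X,y_0,o,z,s,X',o',\psi$ be as in Definition \ref{d:depth}. There are maps $\Theta\colon X\to X'$ and $H\colon[0,3]\times X\to X$, and a constant $C_0\ge1$ depending only on $c$, such that:
\begin{itemize}
\item[$(a)$] $\Theta$ is $(1+\eta)$-Lipschitz, and $\dist(\Theta(y),o')\le s/4$ for all $y$;
\item[$(b)$] $H(0,y)=y$ and $H(3,y)=\psi^{-1}(\Theta(y))$ for all $y$;
\item[$(c)$] $H(t,y)=y$ for all $t$ if $\dist(y,y_0)\le s/5$;
\item[$(d)$] $\dist\big(H(t,y),H(t',y')\big)\le C_0\big(|t-t'|\dist(y,y_0)+\dist(y,y')\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
After rescaling both distances we may assume that $s=1$. Dilations are centered at $o$ in $X$ and at $o'$ in $X'$. Put $D(y):=\dist(y,z)$ and
\[
\phi(r):=\max\big\{0,\min\{r,\tfrac12-r\}\big\},\qquad\chi(y):=\max\big\{0,\min\{1,4D(y)-2\}\big\}.
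\]
Thus $\chi=0$ on $\{D\le\frac12\}$ and $\chi=1$ on $\{D\ge\frac34\}$. For $\tau\in[0,1]$, let $R_\tau$ be the radial map of $X'$ with profile $(1-\tau)r+\tau\phi(r)$. It is $1$-Lipschitz.

Define $\Theta:=R_1\circ\psi$ on $\mathbf B_1(z)$ and $\Theta:=o'$ elsewhere. This map is $(1+\eta)$-Lipschitz on $\mathbf B_1(z)$, equals $o'$ on $\{D\ge\frac12\}$, and takes values within distance $\frac14$ of $o'$. Claim $(a)$ follows.

Next we set
\[
H(t,y):=\begin{cases}
\big(1-t\chi(y)\big)\,y&\text{if }0\le t\le1,\\[2pt]
\big(1-\chi(y)\big)\,\psi^{-1}\big(R_{t-1}(\psi(y))\big)&\text{if }1\le t\le2,\\[2pt]
\big(1-(3-t)\chi(y)\big)\,\psi^{-1}(\Theta(y))&\text{if }2\le t\le3.
\end{cases}
\]
The second line is understood to be $o$ when $D(y)\ge1$. This is consistent with its value on $\{\frac34\le D<1\}$. The three formulas match at $t=1$ and $t=2$, and $(b)$ is clear. If $\dist(y,y_0)\le\frac15$, then $D(y)\le\frac14$. In this case $\chi(y)=0$ and every $R_\tau$ fixes $\psi(y)$, which gives $(c)$.

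By \eqref{e:chart}, all points of $\mathbf B_1(z)$ satisfy $|y|\le3/c$. We claim that $H(t,\cdot)$ is $C/c$-Lipschitz for an absolute constant $C$. In the first line, either $\chi(y)=\chi(y')=1$, or one of the two points lies in $\mathbf B_1(z)$; in both cases the claim follows from \eqref{e:dil}. In the other two lines, the point being dilated lies in $\mathbf B_1(z)$ and is a $(1+\eta)^2$-Lipschitz function of $y$ wherever it is defined, so \eqref{e:dil} applies again. The remaining case in the second line is $D(y)<\frac34$ and $D(y')\ge1$. Then $\dist(y,y')\ge\frac14$ and $|H(t,y)|\le3/c$, and the claim holds.

Finally, the speed of $t\mapsto H(t,y)$ is at most $|y|$, $1+\eta$ and $3/c$ on the three intervals respectively. By $(c)$, it vanishes unless $\dist(y,y_0)>\frac15$. Since $|y|\le\dist(y,y_0)+1/c$, the speed is at most $15c^{-1}\dist(y,y_0)$ in all cases. This proves $(d)$.
\end{proof}

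\section{Decay of the energy}\label{s:decay}

We say that $u\in W^{1,2}(B_r;X)$ is \emph{$\varepsilon$-minimal} in an admissible ball $B_r$ if
\begin{equation}\label{e:epsmin}
\D(u,B_r)\le1\qquad\text{and}\qquad\D(u,B_r)\le\D(v,B_r)+\varepsilon\quad\text{for every competitor }v\text{ in }B_r.
\end{equation}
This is a condition on one ball only, and it allows $u$ to be discontinuous. The aim of this section is the following proposition. In setting (D), it is understood that $\X$ is one of the families $\mathcal O_k$.

\begin{proposition}[Decay]\label{p:decay}
Let $\X$ be a family of cones of finite depth, and let $\delta>0$. There are $\varepsilon>0$ and $\theta_0\in(0,\frac12)$, depending only on $\X$, $\delta$ and the data, with the following property. If $X\in\X$ and $u\in W^{1,2}(B_r;X)$ is $\varepsilon$-minimal in $B_r$, then
\begin{equation}\label{e:decay}
\D(u,B_{\theta r})\le\delta\qquad\text{for some }\theta\in[\theta_0,\tfrac12].
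\end{equation}
\end{proposition}

Throughout the section we normalize so that $r=1$ and $\mm(B_1)=1$.

\subsection{Maps close to a vertex}

\begin{lemma}\label{l:vertex}
For all $L,\delta>0$ there are $\varepsilon>0$ and $\theta_0\in(0,\frac12)$, depending only on $L$, $\delta$ and the data, such that the following holds. Let $X$ be a cone with a vertex $o$, and let $u\in W^{1,2}(B_1;X)$ be $\varepsilon$-minimal with $\int_{B_1}\dist(u,o)^2\le L^2$. Then \eqref{e:decay} holds.
\end{lemma}

\begin{proof}
We assume that $\varepsilon\le1$.

\emph{Step 1: a linear problem for the modulus.} Put
\[
\rho:=\sqrt{1+|u|^2},\qquad\omega:=\rho^{-1}u,\qquad W:=\frac{e(u)-\Gamma(\rho)}{\rho^2}.
\]
The function $\rho$ is a $1$-Lipschitz function of $u$. Hence $W\ge0$, and $W\in L^1(B_1)$ because $\rho\ge1$. The map $\omega$ is the image of $u$ under a radial map, so it is a bounded Sobolev map. Consider the quadratic form
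\[
\mathcal I(f):=\int_{B_1}\big(\Gamma(f)+Wf^2\big),\qquad\text{for which}\qquad\mathcal I(\rho)=\int_{B_1}e(u).
\]
We claim that, if $f\ge0$ is a Sobolev function with $\mathcal I(f)<\infty$, then $f\omega$ is a Sobolev map and
\begin{equation}\label{e:fomega}
e(f\omega)\le\Gamma(f)+Wf^2.
\end{equation}

To see this, let $a:=|u|/\rho$ and $b:=1/\rho$. Since $a^2+b^2=1$, the Leibniz rule gives
\[
\Gamma(fa)+\Gamma(fb)=\Gamma(f)+f^2\big(\Gamma(a)+\Gamma(b)\big)
\]
for bounded $f$. Applying this to the truncations of $\rho$ and using locality, we find that $\rho^2\big(\Gamma(a)+\Gamma(b)\big)=\Gamma(|u|)-\Gamma(\rho)$. If $f$ is bounded, then $f\omega$ is a Sobolev map, and Lemma \ref{l:calc}$(ii)$ yields
\[
e(f\omega)=\Gamma(fa)+\frac{f^2}{\rho^2}e^\perp(u)\le\Gamma(f)+\frac{f^2}{\rho^2}\big(\Gamma(|u|)-\Gamma(\rho)+e^\perp(u)\big)=\Gamma(f)+Wf^2.
\]
For general $f$, apply this to $\min\{f,k\}$ and use Lemma \ref{l:calc}$(iii)$ and locality. This proves the claim.

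By (S2), the space $\mathcal H:=\{\varphi\in W^{1,2}_0(B_{1/2}):\mathcal I(\varphi)<\infty\}$ is a Hilbert space with norm $\mathcal I^{1/2}$. Let $f$ be the unique minimizer of $\mathcal I$ on $\rho+\mathcal H$. The function $|f|$ also belongs to $\rho+\mathcal H$ and has the same energy, so $f\ge0$. The map $f\omega$ equals $u$ outside $B_{1/2}$ and is therefore a competitor. By orthogonality, \eqref{e:epsmin} and \eqref{e:fomega},
\begin{equation}\label{e:close}
\mathcal I(\rho-f)=\mathcal I(\rho)-\mathcal I(f)\le\varepsilon .
\end{equation}

\emph{Step 2: the square of $f$ is a bounded subsolution.} Since $W\in L^1$, all bounded functions $\varphi\in W^{1,2}_0(B_{1/2})$ belong to $\mathcal H$. For such functions,
\begin{equation}\label{e:EL}
\int\big(\Gamma(f,\varphi)+Wf\varphi\big)=0.
\end{equation}
In particular, $f$ is a subsolution in $B_{1/2}$. By \eqref{e:close} and (S2) we have $\int_{B_1}f^2\le C(1+L^2)$. Thus (S3) gives
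\[
S_1\le C(1+L^2),\qquad\text{where }S_j:=\esssup_{B_{4^{-j}}}f^2.
\]
Put $\mu:=\Gamma(f)+Wf^2$. Testing \eqref{e:EL} with $f\varphi$, we obtain
\begin{equation}\label{e:square}
\int\Gamma(f^2,\varphi)=-2\int\mu\varphi\qquad\text{for all bounded }\varphi\in W^{1,2}_0(B_{1/4}).
\end{equation}

\emph{Step 3: choice of the scale.} Let $J$ be a positive integer. The sequence $S_j$ is non-negative and non-increasing, so $S_j-S_{j+1}\le S_1/J$ for some $j\in\{1,\dots,J\}$. Put $\theta:=4^{-j-1}$ and $g:=S_j-f^2$. By \eqref{e:square}, $g$ is a supersolution in $B_{4\theta}$. It satisfies $0\le g\le S_1$ there, and its essential infimum on $B_\theta$ is at most $S_1/J$. So (S4) gives
\begin{equation}\label{e:gsmall}
\fint_{B_{2\theta}}g^2\le S_1^{2-q}\fint_{B_{2\theta}}g^q\le CS_1^2J^{-q}.
\end{equation}

Let $\zeta$ be a cut-off function as in (S1), equal to $1$ on $B_\theta$ and supported in $B_{2\theta}$. For $h>0$, testing the supersolution inequality with $\zeta^2/(g+h)$ gives
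\[
\int\frac{\zeta^2\Gamma(g)}{(g+h)^2}\le4\int\Gamma(\zeta).
\]
Now take $\varphi=\zeta^2$ in \eqref{e:square} and apply the Cauchy--Schwarz inequality:
\[
\int\zeta^2\mu=\int\zeta\,\Gamma(g,\zeta)\le2\Big(\int\Gamma(\zeta)\Big)^{1/2}\Big(\int(g+h)^2\Gamma(\zeta)\Big)^{1/2}.
\]
Letting $h\downarrow0$ and using \eqref{e:gsmall} and (S1), we conclude that
\[
\theta^2\fint_{B_\theta}\mu\le CS_1J^{-q/2}.
\]

Finally, $e(u)=\Gamma(\rho)+W\rho^2\le2\mu+2\big(\Gamma(\rho-f)+W(\rho-f)^2\big)$. Together with \eqref{e:close}, this yields
\[
\D(u,B_\theta)\le C(1+L^2)J^{-q/2}+\frac{2\varepsilon}{\mm(B_{\theta_0})},\qquad\theta_0:=4^{-J-1}.
\]
By the doubling property, $\mm(B_{\theta_0})$ is bounded from below in terms of $J$ and the data. We choose first $J$ and then $\varepsilon$ so that each of the two terms is at most $\delta/2$.
\end{proof}

\subsection{Maps far from the vertices: the proof of Proposition \ref{p:decay}}

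We argue by induction on the depth of $\X$. Let $u$ be $\varepsilon$-minimal in $B_1$. By Lemma \ref{l: poinc-placeholder}%
\ref{l:poinc}, there is $y_0\in X$ such that
\begin{equation}\label{e:y0}
\int_{B_1}\dist(u,y_0)^p\le C_1^p.
\end{equation}
If $y_0$ is a vertex, Lemma \ref{l:vertex} applies with $L=C_1$. This settles the case of depth $0$. In the inductive step, we assume the proposition for the family $\X'$ of Definition \ref{d:depth}.

\emph{Step 1: choice of the constants.} Let $C_2\ge1$ be a constant depending on the data such that $\mm(B_{1/2})\ge1/C_2$. Let $\varepsilon'$ and $\theta_0'$ be given by the proposition for $\X'$ and for $\delta':=\delta/(2C_2)$. By the doubling property, we can fix $\tau>0$, depending only on these numbers, $\delta$ and the data, such that
\begin{equation}\label{e:tau}
\tau\le\min\{1,\varepsilon'\},\qquad\tau\le\tfrac\delta2\,\mm(B_{\theta_0'/2}).
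\end{equation}
Put $\eta:=\tau/42$. Let $c$ be the corresponding constant in Definition \ref{d:depth}, and let $C_0$ be the one in Lemma \ref{l:fold}. In Step 2 we will choose an integer $N$ and then a number $L_0$, depending only on $\tau$, $c$ and the data.

Suppose that $y_0$ is not a vertex, and let $o,z,s,X',o',\psi$ be as in Definition \ref{d:depth}. If $\dist(y_0,o)\le L_0$, then Lemma \ref{l:vertex} applies with $L=L_0+C_1$. We take $\varepsilon$ and $\theta_0$ no larger than the values provided by that lemma, and also so that $\varepsilon\le\tau/12$ and $\theta_0\le\theta_0'/2$. It remains to treat the case $\dist(y_0,o)>L_0$, in which
\begin{equation}\label{e:slarge}
s\ge cL_0.
\end{equation}

\emph{Step 2: interpolation across a thin annulus.} Let $\Theta$ and $H$ be as in Lemma \ref{l:fold}, and put $u':=\Theta\circ u$. Then
\begin{equation}\label{e:pointwise}
e(u')\le(1+\eta)^2e(u)\qquad\text{a.e. in }B_1.
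\end{equation}
Divide $B_{3/4}\setminus B_{1/2}$ into $N$ annuli of width $1/(4N)$. One of them, say $B''\setminus B'$, satisfies
\[
\int_{B''\setminus B'}e(u)\le\frac1N.
\]
By (S1), there is a Lipschitz function $t\colon B_1\to[0,3]$ which equals $3$ on $B'$, has compact support in $B''$, and satisfies $\Gamma(t)\le CN^2$. Define $w:=H(t,u)$. Then $w=\psi^{-1}\circ u'$ on $B'$, and $w=u$ outside $B''$.

Let $Z:=\{\dist(u,y_0)>s/5\}$. We claim that $w$ is a Sobolev map and that
\begin{equation}\label{e:ew}
e(w)^{1/2}\le C_0\,e(u)^{1/2}+2C_0\dist(u,y_0)\,\Gamma(t)^{1/2}\,\mathbf 1_Z.
\end{equation}
If $u$ is bounded, then $w$ is a Sobolev map because $H$ is Lipschitz on bounded sets. Outside $Z$ we have $w=u$ by Lemma \ref{l:fold}$(c)$. On $Z$, the estimate follows from Lemma \ref{l:fold}$(d)$ and Lemma \ref{l:calc}$(i)$, applied on the sets $\{2^i\le\dist(u,y_0)<2^{i+1}\}$, $i\in\mathbb Z$. In general, we apply this to the truncations of $u$ about $o$, and conclude by Lemma \ref{l:calc}$(iii)$ and locality.

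By \eqref{e:y0} and \eqref{e:slarge},
\[
\int_Z\dist(u,y_0)^2\le C_1^p\,(cL_0/5)^{2-p}.
\]
Hence \eqref{e:ew} gives
\begin{equation}\label{e:annulus}
\int_{B''\setminus B'}e(w)\le\frac{2C_0^2}{N}+CC_0^2N^2(cL_0)^{2-p}\le\frac\tau{12},
\end{equation}
where the last inequality is obtained by choosing first $N$ and then $L_0$ large.

\emph{Step 3: the folded map nearly minimizes.} Let $v'$ be a competitor for $u'$ in $B_{1/2}$, extended by $u'$ to $B'$, and assume that $\int_{B'}e(v')\le\int_{B'}e(u')$. The choice $v'=u'$ is allowed. Let $\bar v'$ be the truncation of $v'$ at radius $s/4$ about $o'$. By Lemma \ref{l:fold}$(a)$, it still agrees with $u'$ outside a compact subset of $B_{1/2}$. Therefore
\[
v:=\begin{cases}\psi^{-1}\circ\bar v'&\text{in }B',\\ w&\text{in }B_1\setminus B'\end{cases}
\]
is a competitor for $u$ in $B_1$. It equals $u$ outside $B''$, and $e(v)\le(1+\eta)^2e(v')$ in $B'$. From \eqref{e:epsmin}, \eqref{e:annulus} and $\varepsilon\le\tau/12$ we obtain
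\[
\int_{B'}e(u)\le\int_{B''}e(u)\le(1+\eta)^2\int_{B'}e(v')+\frac\tau6.
\]
Multiply this by $(1+\eta)^2$. We have $(1+\eta)^2\le\frac94$ and $(1+\eta)^4\le1+9\eta$, while $\int_{B'}e(v')\le\frac94$ by \eqref{e:pointwise}. Thus
\begin{equation}\label{e:key}
(1+\eta)^2\int_{B'}e(u)\le\int_{B'}e(v')+21\eta+\frac\tau2=\int_{B'}e(v')+\tau.
\end{equation}

We draw two conclusions. First, \eqref{e:key} and \eqref{e:pointwise} give
\begin{equation}\label{e:nearmin}
\int_{B_{1/2}}e(u')\le\int_{B_{1/2}}e(v')+\tau.
\end{equation}
This inequality is trivial for competitors with more energy than $u'$, so it holds for all competitors. Second, \eqref{e:key} with $v'=u'$ says that the function $(1+\eta)^2e(u)-e(u')$ has integral at most $\tau$ on $B'$. This function is non-negative by \eqref{e:pointwise}. Hence
\begin{equation}\label{e:transfer}
\int_Se(u)\le\int_Se(u')+\tau\qquad\text{for every Borel set }S\subset B_{1/2}.
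\end{equation}

\emph{Step 4: conclusion.} By \eqref{e:pointwise} we have $\D(u',B_{1/2})\le C_2$. Together with \eqref{e:nearmin} and \eqref{e:tau}, this shows that the dilated map $C_2^{-1/2}u'$ is $\varepsilon'$-minimal in $B_{1/2}$. Its target $X'$ belongs to $\X'$. By the inductive hypothesis, there is $\theta\in[\theta_0'/2,\frac14]$ with
\[
\D(u',B_\theta)\le C_2\delta'=\frac\delta2.
\]
Finally, \eqref{e:transfer} and \eqref{e:tau} give
\[
\D(u,B_\theta)\le\D(u',B_\theta)+\frac{\tau}{\mm(B_\theta)}\le\delta.
\]
This proves Proposition \ref{p:decay}.\qed

\section{H\"older continuity: the proofs of the main theorems}\label{s:closing}

We first prove a quantitative statement which contains the three theorems of the Introduction.

\begin{theorem}[H\"older estimate]\label{t:general}
Let the domain be as in Assumption \ref{a:domain}, and let $\X$ be a family of cones of finite depth, with $\X=\mathcal O_k$ in setting {\rm(D)}. There are $\alpha\in(0,1)$ and $\varepsilon_0>0$, depending only on $\X$ and the data, with the following property. Let $X\in\X$, let $u\colon\Omega\to X$ be an $(\varepsilon_0,\kappa,\gamma)$-minimizer, and put $\beta:=\min\{\alpha,\gamma\}$. Then $u$ has a continuous representative, which satisfies
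\begin{equation}\label{e:holder}
\dist(u(x),u(x'))\le C\Big(\D(u,B_r)^{1/2}+\kappa r^\gamma\Big)\Big(\frac{\dist(x,x')}{r}\Big)^\beta
\end{equation}
for every admissible ball $B_r$ and all $x,x'\in B_{r/2}$. The constant $C$ depends only on $\X$, $\gamma$ and the data.
\end{theorem}

\begin{proof}
Let $\varepsilon$ and $\theta_0$ be given by Proposition \ref{p:decay} for $\delta=\frac14$. Put $\varepsilon_0:=\varepsilon/2$ and define $\alpha\in(0,1)$ by $\theta_0^{2\alpha}=\frac14$. For $x\in B_{r/2}$ and $\rho\le r/2$, set
\[
\Phi(\rho):=\max\big\{\D(u,B_\rho(x)),\ 2\varepsilon^{-1}\kappa^2\rho^{2\gamma}\big\}.
\]
If $v$ is a competitor in $B_\rho(x)$ whose energy does not exceed that of $u$, then
\[
\D(u,B_\rho(x))-\D(v,B_\rho(x))\le\varepsilon_0\Phi(\rho)+\kappa^2\rho^{2\gamma}\le\varepsilon\Phi(\rho).
\]
Hence, if $\Phi(\rho)>0$, the map $\Phi(\rho)^{-1/2}u$ obtained by dilating about any vertex is $\varepsilon$-minimal in $B_\rho(x)$. Proposition \ref{p:decay} gives $\theta\in[\theta_0,\frac12]$ such that
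\[
\D(u,B_{\theta\rho}(x))\le\tfrac14\Phi(\rho)\le\theta^{2\alpha}\Phi(\rho).
\]
Therefore $\Phi(\theta\rho)\le\theta^{2\beta}\Phi(\rho)$. If $\Phi(\rho)=0$, this inequality holds trivially with $\theta=\frac12$.

Starting from $\rho_0=r/2$, we obtain radii $\rho_i\downarrow0$ with $\rho_{i+1}\ge\theta_0\rho_i$ and $\Phi(\rho_i)\le(\rho_i/\rho_0)^{2\beta}\Phi(\rho_0)$. By the doubling property, it follows that
\[
\D(u,B_\rho(x))\le CK^2(\rho/r)^{2\beta}\quad\text{for all }\rho\le r/2,\qquad K:=\D(u,B_r)^{1/2}+\kappa r^\gamma.
\]

We conclude by Campanato's argument. Let $\{y_j\}$ be dense in $X$ and put $f_j:=\dist(u,y_j)$. By (S2), the mean oscillation of $f_j$ is at most $CK(\rho/r)^\beta$ on each ball $B_\rho(x)$ as above, and at most $CK$ on $B_r$. Let $x,x'\in B_{r/2}$ be Lebesgue points of all the $f_j$, and let $\rho:=\dist(x,x')$. Summing over dyadic radii, we compare both $f_j(x)$ and $f_j(x')$ with the mean of $f_j$ on $B_{2\rho}(x)$ if $\rho\le r/4$, and with its mean on $B_r$ otherwise. This gives
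\[
|f_j(x)-f_j(x')|\le CK(\rho/r)^\beta.
\]
Taking the supremum over $j$ proves \eqref{e:holder} on a set of full measure. Since $X$ is complete, $u$ has a continuous representative which satisfies \eqref{e:holder} everywhere.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:main}, \ref{t:cones} and \ref{t:dirichlet}]
By Propositions \ref{p:finite} and \ref{p:compact}, Theorem \ref{t:general} applies to all the targets in question. For $\A_Q(\R^n)$ we use the family $\mathcal O_{Q!}$, and for a finite group of order $k$ we use $\mathcal O_k$. In these cases the constants do not depend on $n$ or on $V$. This proves the assertions on H\"older continuity.

It remains to prove \eqref{e:main} for a minimizer $u$. Let $\zeta$ be a cut-off function equal to $1$ on $B_{r/2}$ and supported in $B_r$. For $|h|<1$, the map $(1+h\zeta^2)u$ is a competitor, as one sees by truncating $u$ and using Lemma \ref{l:calc}$(iii)$. By Lemma \ref{l:calc}$(ii)$, its energy density is
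\[
\Gamma\big((1+h\zeta^2)|u|\big)+(1+h\zeta^2)^2e^\perp(u).
\]
Differentiating the energy at $h=0$, we find
\[
\int\zeta^2e(u)=-2\int\zeta|u|\,\Gamma(\zeta,|u|).
\]
Since $\Gamma(|u|)\le e(u)$, the Cauchy--Schwarz inequality gives $\int\zeta^2e(u)\le4\int|u|^2\Gamma(\zeta)$. Thus $\D(u,B_{r/2})\le C\fint_{B_r}|u|^2$. Now \eqref{e:main} follows from \eqref{e:holder} on $B_{r/2}$, with $\kappa=0$ and $\gamma=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:liouville}]
Fix $x,x'\in\R^m$, apply \eqref{e:main} on $B_r(0)$, and let $r\to\infty$.
\end{proof}

\end{document}
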